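\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\n}{\mathfrak{n}}
\numberwithin{equation}{section}

\begin{document}

\title[Complexity of the integral Hasse principle]{Complexity of the integral Hasse principle for Markoff type cubic surfaces}
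\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that deciding whether $x^2+y^2+z^2-xyz=a$ has a solution in integers is NP-complete under randomized reductions. The only input is the integer $a$, which may be assumed to satisfy all local conditions. As a consequence, no obstruction that can be verified in polynomial time accounts for all failures of the integral Hasse principle in this family, unless the polynomial hierarchy collapses.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For an integer $a$, let $\cU_a$ be the Markoff type cubic surface over $\Z$ with equation
\begin{equation}\label{family}
x^2+y^2+z^2-xyz=a.
\end{equation}
The integer $a$ is \emph{admissible} if $\cU_a$ has points over $\RR$ and over every $\Z_p$. An admissible $a$ with $\cU_a(\Z)=\emptyset$ is a failure of the \emph{integral Hasse principle}. We write $\cE$ for the set of failures, and $\cE(A)$ for its intersection with $[-A,A]$.

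Ghosh and Sarnak \cite{GS} showed that the inadmissible integers are exactly those congruent to $3$ modulo $4$ or to $\pm3$ modulo $9$. They also proved that $\#\cE(A)=o(A)$ and that $\#\cE(A)\gg\sqrt{A/\log A}$. Mishra \cite{Mishra} sharpened the upper bound to $O_\epsilon(A(\log A)^{-2+\epsilon})$.

These results leave open the basic question of \emph{which} admissible integers are failures. The customary form of an answer is an obstruction, refining the local conditions, together with a theorem that it is the only one. On the basis of their computations, Ghosh and Sarnak suggested that a simple description of $\cE$ is ``perhaps not possible'' \cite[remarks after Theorem 1.2]{GS}. Our main result gives this suggestion a precise form. Integers are written in binary, so polynomial time means time polynomial in $\log|a|$.

\begin{theorem}\label{main}
The set of integers $a$ with $\cU_a(\Z)\neq\emptyset$ is NP-complete under randomized reductions.

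More precisely, this set belongs to NP. Moreover, for every language $\mathcal L$ in NP there is a probabilistic polynomial time algorithm which turns a word $\sigma$ into a list of admissible integers $a<0$, such that the following holds with probability at least $2/3$.
\begin{enumerate}
\item If $\sigma\in\mathcal L$, then $\cU_a(\Z)\ne\emptyset$ for some $a$ in the list.
\item If $\sigma\notin\mathcal L$, then every $a$ in the list belongs to $\cE$.
\end{enumerate}
\end{theorem}

The proof uses no unproved hypothesis. To state its consequence for obstructions, we say that failures have \emph{short certificates} if $\cE$ belongs to NP. This means that there is a polynomial time test such that $a\in\cE$ if and only if the test accepts $a$ together with some auxiliary data of polynomial length. The data may contain factorizations, number fields, Brauer classes, torsors or a written proof. They may be arbitrarily hard to find.

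\begin{corollary}\label{cor}
If failures of the integral Hasse principle in the family \eqref{family} have short certificates, then the polynomial hierarchy collapses to its second level.
\end{corollary}

\begin{remark}
For $a<0$, the set $\cU_a(\Z)$ is Zariski dense as soon as it is non-empty \cite[\S1]{GS}. So it is equally hard to decide Zariski density. It is also NP-hard, in the same sense, to approximate within any factor the class number $h_M(a)$ of \cite{GS}, which counts the orbits of integral points under the Markoff group.
\end{remark}

The integral Brauer--Manin obstruction for \eqref{family} was computed by Loughran and Mitankin \cite{LM} and by Colliot-Th\'el\`ene, Wei and Xu \cite{CTWX}. It does not explain every failure. The further infinite families of failures in \cite{GS,LM,CTWX} combine reciprocity with reduction theory, and they can still be recognized quickly from the factorization of $a-4$. So it remained possible that a finer obstruction of this kind would be sufficient. Corollary \ref{cor} applies to all such refinements at once.

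The best known NP-completeness theorem for a Diophantine equation is that of Manders and Adleman \cite{MA}, on $ax^2+by=c$ in natural numbers; see also \cite{Lag}. There the instance is stored in three coefficients, and the difficulty comes from the positivity of the variables. In \eqref{family} the polynomial is fixed and the variables are unrestricted.

We now describe the strategy. The fibre $z=z_0$ of \eqref{family} is a norm equation in the quadratic order of discriminant $z_0^2-4$. If $a-z_0^2$ is divisible by many known primes, its solubility depends on subset sums of their ideal classes. This connection is classical; see \cite{BG,BF} for analytic applications and \cite{Mamah} for an algorithmic one. Two difficulties arise when we try to store a hard problem in such a fibre.

The first is that, by \cite{GS,Mishra}, almost every admissible surface has points on other fibres. We therefore take $a=4-2\nu^2$ with $\nu$ odd, as in \cite[Proposition 8.1]{GS}. The reciprocity argument given there forces each coordinate of a solution to be $\pm2$ modulo a prime factor of $\nu$. We deduce that solutions on other fibres are rare when $\nu$ has no small prime factor. This has to be done in arithmetic progressions, losing only powers of logarithms, and rests on a uniform count of hyperbolic lattice points.

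The second is that we cannot control the ideal class of the remaining factor of $a-z_0^2$. We leave it random. The probability that the fibre is soluble then measures the proportion of the class group covered by the subset sums (Theorem \ref{density}). We show that it is NP-hard to distinguish subset sums which cover a cyclic group from those which cover an exponentially small part of it.

We do not determine the order of magnitude of $\#\cE(A)$, which remains open.

\subsection{Structure of the paper}
Section \ref{prelim} relates solutions of \eqref{family} to points on hyperboloids and collects the estimates we need. Section \ref{analysis} proves Theorem \ref{density}, the main arithmetic result. Section \ref{covering} treats the covering problem, and Section \ref{classes} places it inside a class group. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{final}. The lattice point count is proved in the appendix.

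\subsection{Notation}
We put $M(x,y,z)=x^2+y^2+z^2-xyz$ and $R=\Z[\sqrt{-2}]$. The norm of a quadratic field is $\Nm$, and $\tau$ is the divisor function. A prime is called \emph{inert} if it is inert in $R$, that is, congruent to $5$ or $7$ modulo $8$. All implied constants are absolute.

\section{Preliminaries}\label{prelim}

\subsection{Reduction and reciprocity}
The first lemma is Markoff's descent, in the form given in \cite[\S2]{GS}.

\begin{lemma}\label{reduction}
If $\cU_a(\Z)\ne\emptyset$, it contains a point whose coordinates are $O(|a|+1)$. If moreover $a<0$, it contains a point with
\begin{equation}\label{reduced}
3\le z\le y\le x,\qquad z\ll|a|^{1/3},\qquad y\ll|a|^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Take a solution with $|x|+|y|+|z|$ minimal. If one coordinate is $0$ or $\pm1$, the other two are bounded by a positive definite form. If one coordinate is $\pm2$, then $a-4$ is a square and $(\sqrt{a-4},0,2)$ is a solution. If $xyz<0$, then $x^2+y^2+z^2\le a$. In all these cases $a\ge0$ and the lemma holds.

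Otherwise we may assume $3\le z\le y\le x$. As $(yz-x,y,z)$ is also a solution, we have $x\le yz/2$. The polynomial $M$ decreases in $x$ on $[y,yz/2]$, so $a\le M(y,y,z)=z^2-(z-2)y^2$. Hence $(z-3)z^2\le|a|$ and $y^2\le z^2+|a|$, and the bounds follow.
\end{proof}

With $w=2x-yz$, the equation $M(x,y,z)=4-2\nu^2$ is equivalent to
\begin{equation}\label{identity}
w^2+8\nu^2=(y^2-4)(z^2-4).
\end{equation}
For $z\ge3$, let $e(z)$ be the product of the inert primes dividing $z^2-4$ to an odd power.

\begin{lemma}\label{factor}
Let $w,\nu,y,z$ be integers satisfying \eqref{identity}, with $y,z\ge3$. Then $e(y)=e(z)$, and this number $e$ divides $\nu$. There are $\alpha,\beta\in R$ with
\[
y^2-4=e\Nm\alpha,\qquad z^2-4=e\Nm\beta,\qquad e\alpha\beta=w+2\nu\sqrt{-2}.
\]
If $\nu$ is odd and $w=2x-yz$ for an integer $x\ge3$, then $e>1$.
\end{lemma}
\begin{proof}
The left side of \eqref{identity} is the norm of $\xi=w+2\nu\sqrt{-2}$, so it has even valuation at each inert prime. Thus $e(y)=e(z)$ and $e\mid\xi$, whence $e\mid\nu$. Both $(y^2-4)/e$ and $(z^2-4)/e$ have even valuation at each inert prime. Since $R$ has unique factorization, we can distribute the prime factors of $\xi/e$ between two elements having these norms.

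If $\nu$ is odd, then $M(x,y,z)\equiv2\pmod4$, so some coordinate $v$ is odd. Then $v^2-4\equiv5\pmod 8$, which forces $e(v)>1$. By symmetry $e(x)=e(y)=e(z)$.
\end{proof}

\subsection{Points on hyperboloids}
Let $e$ be an odd squarefree positive integer with at least one inert prime factor. Set
\[
\cQ_e=\{(y,\alpha)\in\Z\times R:\ y>0,\ y^2-e\Nm\alpha=4\}.
\]
Let $\cQ_e(m)$ be the set of solutions of $y^2-e\Nm\alpha\equiv4\pmod m$. For $\Omega\subseteq\cQ_e(m)$, put $\mu(\Omega)=\#\Omega/\#\cQ_e(m)$.

Given $0\ne\beta\in R$, let $D=e\Nm\beta$. We attach to a point of $\cQ_e$ the numbers $w\in\Z$, $\nu\in\frac12\Z$ and $s\in\RR$ defined by
\begin{equation}\label{coordinates}
e\alpha\beta=w+2\nu\sqrt{-2},\qquad \frac{w+y\sqrt D}2=\sqrt{2\nu^2+D}\,\exp(s).
\end{equation}
The definition of $s$ makes sense because $y>0$ and
\begin{equation}\label{conic}
w^2-Dy^2=-4(2\nu^2+D).
\end{equation}
Note that $y\ge2\cosh s$. The following estimate is proved in the appendix.

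\begin{proposition}\label{count}
There is a number $\delta_e$ with $1/(e\tau(e))\ll\delta_e\ll\tau(e)/e$, and a partition of $\cQ_e$ into $O(\tau(e))$ sets, called orbits, with the following properties.
\begin{enumerate}
\item On each orbit, $\alpha$ is constant modulo $4$.
\item Let $m$ be squarefree and prime to $2e$, and let $\Omega\subseteq\cQ_e(m)$. Let $0\neq\beta\in R$ and $s_0\in\RR$, and suppose $T=X\sqrt{2/D}\ge1$. Each orbit contains
\[
\delta_e\,\mu(\Omega)\,T+O(m^3T^{31/32})
\]
points which reduce into $\Omega$ and satisfy $0<\nu\le X$ and $s_0\le s<s_0+1$.
\end{enumerate}
\end{proposition}

\subsection{Local densities}
\begin{lemma}\label{local}
Let $p\nmid2e$ be prime and let $c\in\FF_p$. Then $\#\cQ_e(p)=p^2+\left(\frac{-2}p\right)p$, and the following hold.
\begin{enumerate}
\item If $p\nmid\beta$, at most $2p$ points have $\nu=c$.
\item If $D(2c^2+D)\ne0$ in $\FF_p$, at most $p+1$ points have $\nu=c$.
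\item If $D=\lambda^2\neq0$ and $2c^2+D=0$ in $\FF_p$, exactly $p$ points have $\nu=c$ and $w+\lambda y=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first formula is the standard count for a ternary quadratic form. If $p\nmid\beta$, then $\nu$ is a non-zero linear form in $\alpha$. So $\nu=c$ leaves $p$ values of $\alpha$, each with at most two values of $y$. If $p\nmid D$, then $(y,w,\nu)$ are coordinates modulo $p$, and (2) and (3) follow from \eqref{conic}.
\end{proof}

\subsection{Sieve and divisor estimates}
We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in the following form. Suppose that a finite sequence of integers has $\mathcal X\omega(d)+r_d$ terms divisible by $d$, for each squarefree $d$ composed of primes below $Y$. Here $\omega$ is multiplicative and $0\le\omega(p)\le\min(1/2,2/p)$. Then, for an absolute $c>0$, the number of terms with no prime factor below $Y$ is at least
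\begin{equation}\label{sieve}
c\,\mathcal X(\log Y)^{-2}-\sum_{d\le Y^{1/c}}|r_d|.
\end{equation}
We also need the inequality of van der Corput and Landreau \cite{Lan},
\begin{equation}\label{landreau}
\tau(n)^2\ll\sum_{d\mid n,\ d\le n^{1/4}}\tau(d)^{8}.
\end{equation}
Finally, $\tau(z^2-4)^6\le\tau(z-2)^{12}+\tau(z+2)^{12}$. So, by Cauchy's inequality, any set $\mathcal Z$ of integers in $[3,X]$ satisfies
\begin{equation}\label{cauchy}
\sum_{z\in\mathcal Z}\frac{\tau(z^2-4)^3}z\ll(\log X)^{O(1)}\Big(\sum_{z\in\mathcal Z}\frac1z\Big)^{1/2}.
\end{equation}

\section{Density analysis}\label{analysis}
In this section we construct progressions of $\nu$ in which the solubility of $M=4-2\nu^2$ is governed by one class group. Let $Y\ge5$, let $z_0\ge5$ be odd, and let $p_1,\dots,p_r$ be distinct primes, with $r\geq 1$. We assume the following.
\begin{itemize}
\item[(A)] $\Delta:=z_0^2-4=3^bg$, where $b\ge1$ and $g$ is squarefree with no prime factor below $Y$.
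\item[(B)] For each $i$ we have $p_i\ge(2^rz_0)^{10}$, $p_i\equiv1\pmod8$ and $\left(\frac\Delta{p_i}\right)=1$.
\end{itemize}
Since $\Delta\equiv5\pmod8$, the integer $g$ has an inert prime factor. In particular $Y\le g<z_0^2$.

Let $\cO$ be the quadratic order of discriminant $\Delta$, and let $\Cl$ be its narrow class group. The conductor of $\cO$ is a power of $3$. Its units of norm $1$ are $\pm\varepsilon^j$, where $\varepsilon=(z_0+\sqrt\Delta)/2$. Put
\[
N=p_1\cdots p_r,\qquad Q=gN,\qquad H=\#\{\text{classes in $\Cl$ containing an ideal of norm }N\}.
\]
We fix a set $\mathcal N$ of ideals of norm $N$, one from each of these $H$ classes.

By (B), there is an integer $\nu_0$ with
\begin{equation}\label{nuzero}
g\mid\nu_0,\qquad N\mid2\nu_0^2+\Delta.
\end{equation}
It is prime to $N$. Let $\cV$ be the set of $\nu\equiv\nu_0\pmod Q$ in $(0,X]$ with no prime factor below $Y$. Let $\cV^+$ consist of those $\nu\in\cV$ for which $\cU_{4-2\nu^2}(\Z)\ne\emptyset$.

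\begin{theorem}\label{density}
There is an absolute integer $C$ such that, for $X\ge Q^C$ and $\Lambda=\tau(g)\log X$,
\[
\Lambda^{-C}\Big(\frac H{z_0}\Big)^2\ll\frac{\#\cV^+}{X/Q}\ll\Lambda^{C}\Big(\frac H{z_0}+Y^{-1/3}\Big).
\]
\end{theorem}

We first prove the lower bound. For the upper bound, Lemma \ref{reduction} gives each $\nu\in\cV^+$ a solution satisfying \eqref{reduced}. We then treat separately the cases $z=z_0$ and $z\ne z_0$.

\subsection{The lower bound}
Let $\varpi=1+\sqrt{-2}$. We take $e=g$ and $\beta=\varpi^b$, so that $D=\Delta$. The point $(z_0,\varpi\bar\varpi^{b-1})$ lies on $\cQ_g$, and it has $\nu=3^{b-1}g$ because $\varpi^2=-1+2\sqrt{-2}$. By Proposition \ref{count}(1), $\nu$ is an odd multiple of $g$ throughout its orbit.

For a point of this orbit, \eqref{conic} gives $w\equiv y\pmod2$. So $x=(w+yz_0)/2$ is an integer with $M(x,y,z_0)=4-2\nu^2$. The element
\[
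\theta=(w+y\sqrt\Delta)/2\in\cO
\]
has norm $-(2\nu^2+\Delta)$.

Fix $\n\in\mathcal N$, and consider the points of the orbit with
\begin{equation}\label{conditions}
0<\nu\le X,\qquad 0\le s<1,\qquad \nu\equiv\nu_0\pmod N,\qquad \theta\in\n.
\end{equation}
By Lemma \ref{local}(3), the last two conditions define a subset of $\cQ_g(N)$ of measure $\prod_i(p_i+1)^{-1}\gg1/N$. We sift the values of $\nu$ by the primes $p<Y$. By Lemma \ref{local}, the condition $p\mid\nu$ has measure at most $1/2$ for $p=3$, and at most $(p+1)/(p^2-p)\le2/p$ for $p\ge5$. It never holds for $p=2$.

Proposition \ref{count}, with $m=dN$ and $T\asymp X/z_0$, gives remainders $r_d\ll(dN)^3T^{31/32}$. Since $Y,z_0\le Q$, their sum in \eqref{sieve} is negligible when $C$ is large. Hence the number of points satisfying \eqref{conditions} with $\nu\in\cV$ is
\[
\gg\frac{\delta_gX}{Nz_0(\log Y)^2}\gg\frac X{Qz_0\Lambda^2}.
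\]
Let $\varrho(\nu)$ be the number of pairs consisting of an ideal $\n\in\mathcal N$ and such a point with the given value of $\nu$. We have shown that
\begin{equation}\label{first}
\sum_{\nu\in\cV}\varrho(\nu)\gg\frac XQ\cdot\frac H{z_0\Lambda^2}.
\end{equation}

For fixed $\nu$, a pair is determined by the integral ideal $\theta\n^{-1}$. Indeed, if $\theta\n^{-1}=\theta'\n'^{-1}$, then $\theta/\theta'$ has norm $1$. So $\n$ and $\n'$ have the same narrow class, and are equal. Then $\theta/\theta'$ is a power of $\varepsilon$, and the range of $s$ gives $\theta=\theta'$. The norm of $\theta\n^{-1}$ is $gF(\nu)$, where $F(\nu)=(2\nu^2+\Delta)/Q$. This is prime to $3$, and therefore
\[
\varrho(\nu)\le\tau(g)\tau(F(\nu)).
\]
The polynomial $F(\nu_0+Qj)=F(\nu_0)+4\nu_0j+2Qj^2$ has discriminant $-8\Delta$, and its values are prime to $2g$. So it has at most $\tau(d)$ roots modulo any $d$ prime to $3$. Since $F(\nu)^{1/4}\le X/Q$, we obtain from \eqref{landreau} that
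\begin{equation}\label{second}
\sum_{\nu\in\cV}\varrho(\nu)^2\ll\Lambda^{O(1)}X/Q.
\end{equation}
The function $\varrho$ is supported on $\cV^+$. The lower bound follows from \eqref{first}, \eqref{second} and Cauchy's inequality.

\subsection{The distinguished fibre}
In the rest of this section we apply Proposition \ref{count} with $m\le Q$ and $T\gg X^{1/3}$. For $C\ge480$, its error term is then $O(T/Q^2)$.

Suppose that $\nu\in\cV$ has a solution with $z=z_0$. Then $\cO$ contains an element of norm $-(2\nu^2+\Delta)$, and by \eqref{nuzero} this element lies in an ideal $\n'$ of norm $N$. There is $\lambda\in\QQ(\sqrt\Delta)$ of norm $1$ with $\n=\lambda\n'\in\mathcal N$. Multiplying our element by $\pm\lambda\varepsilon^j$, we obtain
\[
\theta=\frac{w+y\sqrt\Delta}2=\sqrt{2\nu^2+\Delta}\,\exp(s)\in\n,\qquad0\le s<\log\varepsilon,
\]
with the same norm. Here $y>0$ and \eqref{identity} holds with $z=z_0$, so $y\ge3$. By Lemma \ref{factor}, these values of $w$ and $\nu$ come from a point of $\cQ_e$ and an element $\beta$ of norm $\Delta/e$, where $e=e(z_0)$ divides $g$.

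There are $H$ choices of $\n$. There are $O(\Lambda^{O(1)})$ choices of $\beta$, of the orbit, and of a unit interval containing $s$. We impose the conditions $\theta\in\n$ and $\nu\equiv\nu_0\pmod{Q/e}$. No prime factor of $g$ divides $\beta$, as $g$ is squarefree. So, by Lemma \ref{local}, these conditions have measure at most
\[
\frac1N\prod_{p\mid g/e}\frac2{p-1}\le\frac{\tau(g)^2e}Q.
\]
Since $\delta_e\ll\tau(e)/e$, Proposition \ref{count} shows that the number of such $\nu$ is
\begin{equation}\label{own}
\ll\Lambda^{O(1)}\frac XQ\cdot\frac H{z_0}.
\end{equation}

\subsection{The other fibres}
Now suppose that $\nu\in\cV$ has a solution satisfying \eqref{reduced} with $z\ne z_0$. Then $z\ll X^{2/3}$ and $y\ll X$. By Lemma \ref{factor}, the number $e=e(z)$ exceeds $1$ and divides $\nu$. Thus
\begin{equation}\label{large}
e(z)\text{ has a prime factor }p\ge Y.
\end{equation}
The solution gives a point of $\cQ_e$ with $|s|\ll\log X$, for one of the $O(\tau(z^2-4))$ elements $\beta$ of norm $(z^2-4)/e$. Here $D=z^2-4$ and $T\asymp X/z$.

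Let $d(z)$ be the product of the primes $p\mid g$ with $p\nmid e$ and $p^2\mid z^2-4$. We keep the congruence $\nu\equiv\nu_0$ only modulo
\[
m=\frac Q{\gcd(e,g)\,d(z)},
\]
which is prime to $2e$. A prime dividing both $m$ and $g$ does not divide $\beta$, so the congruence has measure at most $2/(p-1)\le4/p$ there. At $p_i$ its measure is at most $2/p_i$. This includes the case $p_i\mid\beta$, in which the congruence has no solutions.

Call $z\neq z_0$ \emph{special} if some $p_i$ divides $(z^2-4)(z^2-z_0^2)$. Note that $2\nu_0^2+D\equiv z^2-z_0^2\pmod N$. So, if $z$ is not special, Lemma \ref{local}(2) improves the measure at each $p_i$ to at most $1/p_i$. We apply Proposition \ref{count} and sum over $z$, $\beta$, the orbits and the intervals for $s$. The number of $\nu$ under consideration is
\begin{equation}\label{others}
\ll\Lambda^{O(1)}\frac XQ\Big(\Sigma_1+\Sigma_2+\frac1Q\Big),
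\end{equation}
where
\[
\Sigma_1=\sum_{\substack{3\le z\le X\\ \text{\eqref{large} holds}}}\frac{\tau(z^2-4)^3}z\cdot\frac{\gcd(e(z),g)}{e(z)}\,d(z),
\qquad
\Sigma_2=2^rg\sum_{\substack{3\le z\le X\\ z\text{ special}}}\frac{\tau(z^2-4)^3}z.
\]

A special $z$ lies in one of four residue classes modulo some $p_i$, and satisfies $z\ge p_i-z_0$. Hence the sum of $1/z$ over special $z\le X$ is $O(r(2^rz_0)^{-10}\log X)$. By \eqref{cauchy},
\begin{equation}\label{sigma2}
\Sigma_2\ll\Lambda^{O(1)}z_0^{-3}\ll\Lambda^{O(1)}Y^{-1}.
\end{equation}

For $\Sigma_1$ we choose a prime as in \eqref{large}, and obtain
\[
\Sigma_1\le\sum_{d\mid g}\ \sum_{\substack{p\ge Y\\ p\nmid d}}\frac{\gcd(p,g)}p\,S(d,p),
\qquad
S(d,p)=d\sum_{\substack{3\le z\le X\\ d^2p\mid z^2-4}}\frac{\tau(z^2-4)^3}z.
\]
The integers $z$ in $S(d,p)$ lie in $2\tau(d)$ classes modulo $d^2p$. By \eqref{cauchy}, those with $z>d^2p$ contribute
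\[
\ll d\,(\log X)^{O(1)}\Big(\frac{\tau(d)}{d^2p}\Big)^{1/2}\ll\Lambda^{O(1)}p^{-1/2}.
\]
At most $2\tau(d)$ terms remain. In each of them write $z^2-4=d^2n$. Then $n\ge p$ and $z>d\sqrt n$, so the term is at most $\tau(d)^6\tau(n)^3n^{-1/2}\ll\tau(d)^6p^{-1/3}$. Therefore $S(d,p)\ll\Lambda^{O(1)}p^{-1/3}$, and
\begin{equation}\label{sigma1}
\Sigma_1\ll\Lambda^{O(1)}\Big(\sum_{p\ge Y}p^{-4/3}+\sum_{p\mid g}p^{-1/3}\Big)\ll\Lambda^{O(1)}Y^{-1/3}.
\end{equation}
The upper bound in Theorem \ref{density} follows from \eqref{own}, \eqref{others}, \eqref{sigma2} and \eqref{sigma1}. \qed

\section{A covering problem}\label{covering}
An instance of \emph{Exact Cover} is a family of three-element subsets $S_1,\dots,S_\ell$ of $\{1,\dots,3k\}$, with $\ell\ge k\geq 1$. It is \emph{positive} if $k$ of the subsets cover $\{1,\dots,3k\}$, and \emph{negative} otherwise. Deciding which case holds is NP-complete \cite{GJ}. The first step of the next proof adapts the reduction from set cover to the covering radius of codes in \cite{GMR}.

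\begin{proposition}\label{cover}
Given an instance of Exact Cover and an integer $n\ge\ell$, one can compute in time $n^{O(1)}$ a power $f$ of $3$, with $\log f\ge n$, and a list $t_1,\dots,t_{r_1}\in\Z/f\Z$, such that the following hold.
\begin{enumerate}
\item If the instance is positive, every element of $\Z/f\Z$ is a subset sum of the list.
\item If it is negative, at most $\exp(1-n)f$ elements are subset sums.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $q$ be the least power of $3$ with $q\ge6k$. Put $v=\ell q^3$, and let $W$ be the least power of $3$ with $W\ge2v$. We first form a list in $(\Z/q\Z)^{3k}\times\Z/W\Z$. For each $i$ and each vector $\mathbf x$ with support in $S_i$, it contains the element $(\mathbf x,1)$. To these $v$ elements we add $v'=W+2k-1-v\ge v$ copies of $(\mathbf0,1)$. The list has $W+2k-1$ elements, and their first components have sum zero.

Suppose that the instance is positive. Every vector $\mathbf y$ is the sum of the first components of $k$ among the first $v$ elements. Applying this to $-\mathbf y$ and taking the complement, it is also such a sum with $v-k$ elements. By adding copies of $(\mathbf0,1)$, we obtain $\mathbf y$ from a sublist of any length in $[k,W+k-1]$. So the subset sums cover the group.

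Suppose that the instance is negative, and let $\mathbf y$ have no zero coordinate. A sublist giving $\mathbf y$ has at least $k+1$ elements. So has its complement, which gives $-\mathbf y$. Its length therefore lies in $[k+1,W+k-2]$, and $(\mathbf y,k)$ is not a subset sum. The proportion of the group which is missed is at least $(1-1/q)^{3k}/W\ge1/(2W)$.

Now take the product of $2Wn$ copies of the group, with a copy of the list in each factor. We obtain a list of some length $V$ in a group $\prod_{0\le j<J}\Z/q_j\Z$, where every $q_j$ divides $W$. Its subset sums cover everything in the positive case, and a proportion at most $\exp(-n)$ in the negative case.

It remains to pass to a cyclic group. Let $B$ be the least power of $3$ with $B\ge3VJW$. Put $f=B^J$ and $B_j=B/q_j$. Replace each element $(x_j)$ of the list, where $0\le x_j<q_j$, by $\sum_jB_jx_jB^j\in\Z/f\Z$. Then add $B_j+V$ copies of $B^j$ for each $j$.

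A sublist with old sum $(y_j)$, where $0\le y_j<q_j$, has new sum $\sum_j(B_jy_j+c_j)B^j$, with carries $0\le c_j\le V$. Together with the added elements it gives the sums
\[
\sum_j(B_jy_j+d_j)B^j,\qquad c_j\le d_j\le c_j+B_j+V.
\]
All choices with $V\le d_j<V+B_j$ are available, whatever the carries. Since $B_jy_j+d_j-V$ then runs over all digits in base $B$, this proves (1). On the other hand, we always have $0\le d_j\le B_j+2V$. So in the negative case the proportion covered is at most
\[
\exp(-n)\prod_j\Big(1+\frac{2V+1}{B_j}\Big)\le\exp(-n)(1+1/J)^J\le\exp(1-n).\qedhere
\]
\end{proof}

\section{Primes in the class group}\label{classes}
Let $f$ be a large power of $3$, and put $U=f^6$. For an integer $u\in[U,2U)$, we set
\begin{equation}\label{choice}
z_0=2+f^3u,\qquad g=u(f^3u+4),\qquad\Delta=z_0^2-4=f^3g.
\end{equation}
We call $u$ \emph{sifted} if $g$ has no prime factor below $Y$.

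\begin{lemma}\label{good}
Suppose that $f,Y\to\infty$ with $Y=f^{o(1)}$. Then $\gg U(\log Y)^{-2}$ values of $u$ are sifted. All but a proportion $o(1)$ of them have the following properties, where $c>0$ is absolute.
\begin{enumerate}
\item $g$ is squarefree and $\tau(g)\le(\log f)^{O(1)}$.
\item No Dirichlet $L$-function of a real character of conductor dividing $8\Delta$ vanishes in $[1-c/\log f,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{sieve}. For sifted $u$, the numbers $u$ and $f^3u+4$ are coprime and $O(U^{3/2})$. So $g$ fails to be squarefree for $O(U/Y+U^{3/4})$ sifted values. By \eqref{landreau} and Cauchy's inequality, $\sum_u\tau(g)\ll U(\log f)^{O(1)}$. With a suitable exponent, the bound on $\tau(g)$ therefore fails for $O(U(\log f)^{-3})$ values.

By the Landau--Page theorem, at most one primitive real character of conductor at most $f^{20}$ has a zero as in (2). For large $f$ its conductor does not divide $24$, and so has a prime factor $p\ge5$. If this conductor divides $8\Delta$ for a sifted $u$, then $p\mid g$ and $p\ge Y$. This happens for $O(U/Y)$ values of $u$.
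\end{proof}

We call a sifted $u$ \emph{good} if it has these properties, and fix a good $u$ for the rest of the section. Condition (A) then holds, and we use the notation $\cO$, $\Cl$, $\varepsilon$ of Section \ref{analysis}.

Let $K=\QQ(\sqrt\Delta)$ and $D_0=fg$. The localization of $\cO$ at $3$ is $\cO_{(3)}=\Z_{(3)}[f\sqrt{D_0}]$. As usual, we identify $\Cl$ with the group of fractional ideals of $K$ prime to $3$, modulo those generated by elements of $\cO_{(3)}^\times$ of positive norm. For $\gamma=m+m'\sqrt{D_0}\in\Z[\sqrt{D_0}]$ with $3\nmid m$ and $\Nm\gamma>0$, put $t(\gamma)=m'/m\in\Z/f\Z$.

\begin{lemma}\label{subgroup}
There is an injective homomorphism $\mathfrak c:\Z/f\Z\to\Cl$ such that each of these ideals $(\gamma)$ has class $\mathfrak c(t(\gamma))$.
\end{lemma}
\begin{proof}
Since $f\mid D_0$, we have $t(\gamma\gamma')=t(\gamma)+t(\gamma')$. Also $t(\bar\gamma)=-t(\gamma)$, and $t(\gamma)=0$ exactly when $\gamma\in\cO_{(3)}^\times$. Every value of $t$ occurs. So $\mathfrak c$ is a well defined homomorphism.

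If it is not injective, its kernel contains an element $t(\gamma)$ of order $3$. Then $\gamma\in\eta\,\cO_{(3)}^\times$ for a unit $\eta$ of $K$ of norm $1$, with $\eta\notin\cO$ and $\eta^3\in\cO$. Thus $\eta^3=\pm\varepsilon^j$ with $3\nmid j$, and $\varepsilon$ is the cube of a unit of norm $1$. If that unit has trace $v$, then $z_0=v^3-3v$ and $z_0+2=(v+2)(v-1)^2$. This is impossible, because $z_0+2$ divides the squarefree integer $g$ and $z_0>2$.
\end{proof}

\begin{lemma}\label{primes}
Let $\log P\ge(\log z_0)^3$. Let $\mathcal P$ be the set of primes $p\in[P,2P]$ with $p\equiv1\pmod8$ and $\left(\frac\Delta p\right)=1$.
\begin{enumerate}
\item We have $\#\mathcal P\gg P/\log P$. If $p\in\mathcal P$ is uniformly random, the probability that a prime ideal above $p$ lies in a given class of $\Cl$ is $O((\log P)^2/z_0)$.
\item Given $t\in\Z/f\Z$, a random procedure running in time $(\log P)^{O(1)}$ finds, with probability $\gg(\log P)^{-3}$, a prime $p\in\mathcal P$ which is the norm of an ideal in the class $\mathfrak c(t)$. This remains true if at most $\sqrt P$ primes are excluded.
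\end{enumerate}
\end{lemma}
\begin{proof}
We use the classical zero-free region and the resulting prime number theorem for Dirichlet characters and for Hecke characters of $K$ \cite[Theorems 5.13 and 5.35]{IK}. We apply them to the real characters modulo $8\Delta$, and to the characters of the narrow class group of discriminant $64\Delta$. Only a real character can have an exceptional zero. By genus theory, the $L$-function of a real class group character is, up to finitely many Euler factors, a product of two Dirichlet $L$-functions covered by Lemma \ref{good}(2). Consequently, for every character in question, the prime number theorem on $[P,2P]$ holds with error $O(P\exp(-c'\sqrt{\log P}))$. This saves more than any fixed power of $z_0$.

It follows that $\#\mathcal P\gg P/\log P$. The class number of discriminant $64\Delta$ is $O(z_0\log z_0)$. So it also follows that every primitive form of that discriminant represents
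\begin{equation}\label{represented}
\gg\frac P{z_0(\log P)^2}
\end{equation}
primes in $[P,2P]$.

For (1), fix an ideal $\mathfrak a$ in the inverse of the given class. Ideals of norm at most $2P$ in the given class correspond to totally positive $\gamma\in\mathfrak a$ with $\Nm\gamma\le2P\Nm\mathfrak a$, up to powers of $\varepsilon$. The points $(\gamma,\bar\gamma)$ can be chosen in $O(\log z_0)$ rectangles of area $O(P\Nm\mathfrak a)$. Make such a rectangle into a square by a diagonal map of determinant $1$. The image of $\mathfrak a$ is a lattice of covolume $\sqrt\Delta\Nm\mathfrak a$, whose non-zero vectors have length at least $\sqrt{\Nm\mathfrak a}$. So the square contains $O(P/z_0+\sqrt P)=O(P/z_0)$ lattice points. This proves (1).

For (2), choose $0\le t'<f$ with $4t'\equiv t\pmod f$. Consider the lattice of elements
\[
\gamma=m+4(t'm+fm')\sqrt{D_0},\qquad m,m'\in\Z.
\]
Its norm form is primitive of discriminant $64\Delta$. If $\Nm\gamma$ is a prime in $[P,2P]$, then $\gcd(m,6)=1$, the prime belongs to $\mathcal P$, and $t(\gamma)=t$.

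The lattice is stable under $\Z+8\cO$, which contains $\varepsilon^{48}$. So each prime counted in \eqref{represented} is attained at a point $(\gamma,\bar\gamma)$ in one of the rectangles
\[
(0,2^j\sqrt P]\times(0,2^{2-j}\sqrt P],\qquad1\le j\le100\log z_0.
\]
The lattice has covolume $8\sqrt\Delta$. Its given basis has length $O(z_0)$, which is much less than the sides of these rectangles. Choose $j$ at random, and choose a random point, to polynomially many digits, in the concentric rectangle of twice the size. Round its coordinates in the given basis, and test whether the resulting $\Nm\gamma$ is a prime in $[P,2P]$. Each lattice point in one of the original rectangles is selected with probability $\gg z_0/(P\log z_0)$. Together with \eqref{represented}, this proves (2).
\end{proof}

To cover the quotient of $\Cl$ by the image of $\mathfrak c$, we use random subset products, as in \cite{ER}. Let $r_0$ be the integer with $z_0\le2^{r_0}f<2z_0$.

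\begin{lemma}\label{random}
Choose $r_0$ primes in $\mathcal P$ independently and uniformly. Let $c_1,\dots,c_{r_0}$ be the classes of prime ideals above them, selected by any fixed rule. With probability $1-O(1/\log P)$, the products $\prod_{i\in I}c_i^2$, for $I\subseteq\{1,\dots,r_0\}$, meet at least $2^{r_0}/(\tau(g)(\log P)^3)$ cosets of $\mathfrak c(\Z/f\Z)$.
\end{lemma}
\begin{proof}
By genus theory, the $2$-torsion subgroup of $\Cl$ has order $\tau(g)$. Let $I\ne I'$, and fix all the $c_i$ except one whose index lies in exactly one of $I$ and $I'$. At most $f\tau(g)$ values of this class put the two products in the same coset. By Lemma \ref{primes}(1), this has probability $O(2^{-r_0}\tau(g)(\log P)^2)$.

By Markov's inequality, with the stated probability there are at most $2^{r_0}\tau(g)(\log P)^3$ pairs $(I,I')$ giving the same coset, including those with $I=I'$. The lemma follows from Cauchy's inequality.
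\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
Membership in NP follows from Lemma \ref{reduction}. For the second assertion it suffices to treat Exact Cover. Given an instance, let $n$ be the larger of its length and a sufficiently large constant. Put $Y=n^{6\kappa+6}$, where $\kappa$ is an absolute integer chosen below. The algorithm is as follows.

\begin{enumerate}
\item Compute $f$ and $t_1,\dots,t_{r_1}$ by Proposition \ref{cover}.
\item Choose a uniformly random sifted $u$, using repeated sampling and trial division. Define $z_0$, $g$, $\Delta$ by \eqref{choice}. With $r_0$ as in Lemma \ref{random}, put $r=r_0+r_1$ and $P=2^{(r+\lceil2\log z_0\rceil)^3}$.
\item Choose $r_0$ independent random primes in $\mathcal P$. Then use Lemma \ref{primes}(2) to find $r_1$ further distinct primes, belonging to the classes $\mathfrak c(t_1),\dots,\mathfrak c(t_{r_1})$. Call all these primes $p_1,\dots,p_r$.
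\item Find $\nu_0$ satisfying \eqref{nuzero}, by extracting square roots modulo the $p_i$ and applying the Chinese remainder theorem. Put $Q=gp_1\cdots p_r$ and $X=Q^C$.
\item Choose $n^{\kappa+1}$ independent random integers $\nu\equiv\nu_0\pmod Q$ in $(0,X]$. Discard those with a prime factor below $Y$, and output $4-2\nu^2$ for the others.
\end{enumerate}

Each random search is stopped after a suitable polynomial number of trials. If a search fails, or two of the primes coincide, we output the empty list. All the integers involved have $n^{O(1)}$ digits, so the algorithm runs in polynomial time. Each output is negative, congruent to $2$ modulo $4$, and prime to $3$. It is therefore admissible.

By Lemmas \ref{good}, \ref{primes} and \ref{random}, the following hold with probability $1-o(1)$ as $n\to\infty$: the integer $u$ is good, all searches succeed, the primes are distinct, and the conclusion of Lemma \ref{random} holds. We assume this from now on. Conditions (A) and (B) are then satisfied.

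Let $c_i$ be the class of the chosen prime ideal above $p_i$. Its conjugate has class $c_i^{-1}$. So the ideals of norm $N$ have the classes $\prod_ic_i^{\pm1}$, and
\[
H=\#\Big\{\prod_{i\in I}c_i^2:\ I\subseteq\{1,\dots,r\}\Big\}.
\]
Multiplication by $2$ is an automorphism of $\Z/f\Z$. If the instance is positive, the last $r_1$ classes therefore produce the whole subgroup $\mathfrak c(\Z/f\Z)$. This subgroup has order $f$ by Lemma \ref{subgroup}, and Lemma \ref{random} gives
\[
H\ge\frac{2^{r_0}f}{\tau(g)(\log P)^3}\ge\frac{z_0}{n^{O(1)}}.
\]
If the instance is negative, Proposition \ref{cover} gives
\[
H\le2^{r_0}\exp(1-n)f\le2\exp(1-n)z_0.
\]

Let $\Pi=\#\cV^+/(X/Q)$. This is the probability that one sample in step (5) is retained and gives a surface with an integral point. We have $\Lambda\le n^{O(1)}$, and none of the exponents in our bounds for $\Lambda$ and $H$ depends on $\kappa$. By Theorem \ref{density}, we may therefore fix $\kappa$ so that, for large $n$,
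\[
\Pi\ge n^{-\kappa}\ \text{ in the positive case},\qquad
\Pi\le n^\kappa\big(\exp(-n)+Y^{-1/3}\big)\ \text{ in the negative case}.
\]
In the positive case, one of the $n^{\kappa+1}$ samples lies in $\cV^+$ with probability at least $1-\exp(-n)$. In the negative case, this happens with probability at most
\[
n^{2\kappa+1}\big(\exp(-n)+n^{-2\kappa-2}\big)=o(1).
\]
The algorithm is thus correct with probability $1-o(1)$, which proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\cE$ belongs to NP, and let $\mathcal L$ be any language in NP. Given $\sigma$, a verifier runs the algorithm of Theorem \ref{main} with public random bits. It then asks a prover for a certificate of $a\in\cE$ for each output $a$. The prover can comply with probability at least $2/3$ if $\sigma\notin\mathcal L$, and at most $1/3$ if $\sigma\in\mathcal L$. Hence $\mathrm{coNP}\subseteq\mathrm{AM}$. By the theorem of Boppana, H\aa stad and Zachos \cite{BHZ}, this inclusion collapses the polynomial hierarchy to its second level.
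\end{proof}

\appendix
\section{Uniformity in the hyperbolic lattice point count}
Here we prove Proposition \ref{count}. The method, which combines smoothing with a spectral gap, is standard; see \cite{GN}. We give the details because we need the error term to be independent of the group, the orbit and the position of the region.

Let $G=\mathrm{SL}_2(\RR)$, with the Haar measure whose image on the hyperbolic plane $\mathbb H$ is area. The \emph{Fermi coordinates} $(\rho,s)$ about a geodesic are the signed distance to the geodesic and the arclength coordinate of the nearest point on it. The area element is $\cosh\rho\,d\rho\,ds$. So the region
\[
\mathcal R=\{0<\sinh\rho\le T,\ s_0\le s<s_0+1\}
\]
has area $T$.

\begin{lemma}\label{lattice}
Let $\Gamma\subset G$ be a cocompact lattice with integer traces. Suppose that the non-zero Laplace eigenvalues of $\Gamma\backslash\mathbb H$ are at least $3/16$. For any geodesic, any $s_0$, any $\zeta_0\in\mathbb H$ and any $T\ge1$,
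\[
\#\{\gamma\in\Gamma:\gamma\zeta_0\in\mathcal R\}=\frac T{\vol(\Gamma\backslash G)}+O(T^{31/32}).
\]
\end{lemma}
\begin{proof}
Let $G_\epsilon$ be the symmetric neighbourhood of the identity consisting of matrices $1+u$ whose perturbation $u$ has entries of size at most $\epsilon$. A cocompact lattice has no parabolic elements, so only the identity of $\Gamma$ has trace $2$. Hence there is an absolute $\epsilon_0>0$ such that $hG_\epsilon$ injects into $\Gamma\backslash G$ for all $h\in G$ and $\epsilon\le\epsilon_0$. In particular $\vol(\Gamma\backslash G)\gg1$.

The hypotheses are invariant under conjugation. So we may assume that $s_0=0$ and that, in the upper half-plane, $s=\log|\zeta|$ and $\sinh\rho=\pm\operatorname{Re}\zeta/\operatorname{Im}\zeta$. Put $B=\{h\in G:hi\in\mathcal R\}$.

For $|\zeta|\asymp1$, an element of $G_\epsilon$ moves $\zeta$ a Euclidean distance $O(\epsilon)$ and multiplies $\operatorname{Im}\zeta$ by $1+O(\epsilon)$. It thus changes $\sinh\rho$ by $O(\epsilon\cosh\rho)$, and changes $\rho$ and $s$ by $O(\epsilon)$. Multiplying $h$ on the right by an element of $G_\epsilon$ moves $hi$ a hyperbolic distance $O(\epsilon)$, with the same effect on $\rho$ and $s$. By enlarging or shrinking the ranges of $\rho$ and $s$ by $O(\epsilon)$, we obtain regions $\mathcal R^\pm$ of area $T+O(\epsilon T)$ whose preimages $B^\pm$ in $G$ satisfy
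\[
G_\epsilon B^-G_\epsilon\subseteq B,\qquad G_\epsilon BG_\epsilon\subseteq B^+.
\]

Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$. The operator $\pi(B^\pm)=\int_{B^\pm}\pi(h)\,dh$ has kernel $\#\{\gamma:h^{-1}\gamma h'\in B^\pm\}$. Choose $h_0$ with $h_0i=\zeta_0$. Let $\psi$ and $\psi_0$ be the indicator functions of the images of $G_\epsilon$ and $h_0G_\epsilon$, normalized to have integral $1$. Their squared norms are $O(\epsilon^{-3})$. Our count lies between the two numbers $\langle\pi(B^\pm)\psi_0,\psi\rangle$. The constant functions contribute $T/\vol(\Gamma\backslash G)+O(\epsilon T)$ to each.

The sets $B^\pm$ are invariant under right multiplication by $\mathrm{SO}(2)$. So $\pi(B^\pm)^*\pi(B^\pm)$ vanishes on the orthogonal complement of $L^2(\Gamma\backslash\mathbb H)$. It acts on a Laplace eigenfunction of eigenvalue $\lambda$ by the scalar
\[
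\int_{\mathcal R^\pm}\int_{\mathcal R^\pm}\varphi_\lambda(\operatorname{dist}(\zeta,\zeta'))\,d\zeta\,d\zeta',
\]
where $\varphi_\lambda$ is the spherical function. For $\lambda\ge3/16$ we have $|\varphi_\lambda(d)|\le\varphi_{3/16}(d)\ll\exp(-d/4)$. Splitting at distance $\log T$, we see that the inner integral is $O(T^{3/4})$. Hence $\pi(B^\pm)$ has norm $O(T^{7/8})$ on the complement of the constants. The total error is $O(\epsilon T+\epsilon^{-3}T^{7/8})$, and we take $\epsilon=\epsilon_0T^{-1/32}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Consider the quaternion order $\mathfrak O=R\oplus Rj$, where $j^2=e$ and $j\alpha=\bar\alpha j$. Its algebra is split over $\RR$ and ramified at each inert prime dividing $e$. Let $\Gamma(m)$ be the group of elements of $\mathfrak O$ of reduced norm $1$ which are congruent to $1$ modulo $m\mathfrak O$. These groups are cocompact congruence lattices in $G$. They satisfy the hypotheses of Lemma \ref{lattice}, by Selberg's bound \cite{Sel} and the Jacquet--Langlands correspondence \cite{JL}.

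Identify $(y,\alpha)\in\Z\times R$ with $\sqrt{-2}\,(y+\alpha j)$. These are exactly the elements of trace zero in the two-sided ideal $\sqrt{-2}\,\mathfrak O$. Such an element has square $-2(y^2-e\Nm\alpha)$. The real solutions of $y^2-e\Nm\alpha=4$ with $y>0$ form a model of $\mathbb H$, on which $G$ acts by conjugation. We partition $\cQ_e$ into orbits of $\Gamma(4)$. Property (1) is then immediate. The action is free, because an order of $\QQ(\sqrt{-2})$ has only the units $\pm1$, and $-1\notin\Gamma(4)$. Put $\delta_e=1/\vol(\Gamma(4)\backslash G)$.

The reduced discriminant of $\mathfrak O$ is $8e$. Enlarge $\mathfrak O$ at the prime $2$ to an order $\mathfrak O'$ which is maximal there. The index divides $8$, so $\Gamma(4)$ has bounded index in the norm one group of $\mathfrak O'$. The reduced discriminant $e'$ of $\mathfrak O'$ is $e$ or $2e$, and $\mathfrak O'$ is an Eichler order of squarefree level. Its norm one group has coarea $\frac\pi3\prod_{p\mid e'}(p\pm1)$, with the minus sign at the ramified primes \cite[Chapter 39]{Voight}. This gives the bounds for $\delta_e$.

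A point of $\cQ_e$ defines an optimal embedding of $\Z[\sqrt{-8}]$ or $\Z[\sqrt{-2}]$ into $\mathfrak O'$. By Eichler's formula \cite[Chapter 30]{Voight}, the number of such embeddings up to conjugation by units is the class number of the quadratic order, times a factor at most $2$ for each prime dividing $e'$. Hence there are $O(\tau(e))$ orbits.

Given $\beta$, define $\rho$ by $\sinh\rho=\nu\sqrt{2/D}$. By \eqref{coordinates} and \eqref{conic},
\[
y=2\cosh\rho\cosh s,\qquad w=2\sqrt D\cosh\rho\sinh s.
\]
So $(\rho,s)$ are Fermi coordinates about the geodesic $\nu=0$, and the region in (2) is $\mathcal R$.

By strong approximation \cite[Chapter 28]{Voight}, we have $\Gamma(4)/\Gamma(4m)\cong\mathrm{SL}_2(\Z/m\Z)$. This group acts transitively on $\cQ_e(m)$. Indeed, for $p\mid m$, the set $\cQ_e(p)$ is a regular semisimple conjugacy class of $\mathrm{GL}_2(\FF_p)$, and the determinant is surjective on the centralizer of each of its elements. Fix a point of a given orbit. A proportion $\mu(\Omega)$ of the cosets of $\Gamma(4m)$ in $\Gamma(4)$ move it into $\Omega$, and there are at most $m^3$ cosets. Applying Lemma \ref{lattice} to $\Gamma(4m)$, once for each of these cosets, proves (2).
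\end{proof}

\begin{thebibliography}{CTWX20}

\bibitem[BG06]{BG} V. Blomer and A. Granville, \emph{Estimates for representation numbers of quadratic forms}, Duke Math. J. \textbf{135} (2006), 261--302.

\bibitem[BHZ87]{BHZ} R. Boppana, J. H\aa stad and S. Zachos, \emph{Does co-NP have short interactive proofs?}, Inform. Process. Lett. \textbf{25} (1987), 127--132.

\bibitem[BF11]{BF} J. Bourgain and E. Fuchs, \emph{On representation of integers by binary quadratic forms}, arXiv:1105.3698.

\bibitem[CTWX20]{CTWX} J.-L. Colliot-Th\'el\`ene, D. Wei and F. Xu, \emph{Brauer--Manin obstruction for Markoff surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020), 1257--1313.

\bibitem[ER65]{ER} P. Erd\H os and A. R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. \textbf{14} (1965), 127--138.

\bibitem[GJ79]{GJ} M. R. Garey and D. S. Johnson, \emph{Computers and intractability}, Freeman, 1979.

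\bibitem[GS22]{GS} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022), 689--749.

\bibitem[GN12]{GN} A. Gorodnik and A. Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. \textbf{663} (2012), 127--176.

\bibitem[GMR05]{GMR} V. Guruswami, D. Micciancio and O. Regev, \emph{The complexity of the covering radius problem}, Comput. Complexity \textbf{14} (2005), 90--121.

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[JL70]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[Lag06]{Lag} J. C. Lagarias, \emph{Succinct certificates for solutions to binary quadratic Diophantine equations}, arXiv:math/0611209.

\bibitem[Lan89]{Lan} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

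\bibitem[LM21]{LM} D. Loughran and V. Mitankin, \emph{Integral Hasse principle and strong approximation for Markoff surfaces}, Int. Math. Res. Not. (2021), 14086--14122.

\bibitem[Mam25]{Mamah} M. Mamah, \emph{Enhanced algorithms for the representation of integers by binary quadratic forms: reduction to subset sum}, arXiv:2502.11402.

\bibitem[MA78]{MA} K. L. Manders and L. Adleman, \emph{NP-complete decision problems for binary quadratics}, J. Comput. System Sci. \textbf{16} (1978), 168--184.

\bibitem[Mis24]{Mishra} H. Mishra, \emph{Integral Hasse principle for Markoff type cubic surfaces}, with an appendix by V. Y. Wang, arXiv preprint, August 2024.

\bibitem[Sel65]{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965), 1--15.

\bibitem[Voi21]{Voight} J. Voight, \emph{Quaternion algebras}, Grad. Texts in Math. \textbf{288}, Springer, 2021.

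\end{thebibliography}
\end{document}
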